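\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\ol}{\overline}
\newcommand{\FT}{\mathrm{FT}}
\DeclareMathOperator{\KhR}{KhR}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
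\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Seifert surfaces in the four-ball]{On Khovanov--Rozansky homology and the equivalence of Seifert surfaces in the four-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a knot can bound infinitely many minimal genus Seifert surfaces which remain distinct, up to smooth isotopy rel boundary, after they are pushed into the four-ball. Examples exist in every positive genus, and the surfaces in each family are topologically isotopic rel boundary. To tell them apart we refine the cobordism maps of Khovanov--Rozansky homology, assigning a class in homological degree $-1$ to each loop on a surface. We evaluate these classes by hand in the $\gl_4$ theory.
\end{abstract}
\maketitle

\section{Introduction}
A knot can have several Seifert surfaces of minimal genus, and how many it has depends on which surfaces we agree to identify. Hedden, Juh\'asz and Sarkar \cite{HJS} used sutured Floer homology to find knots with any prescribed finite number, or more, of surfaces which are distinct up to isotopy of $S^3$. If the isotopy must fix the knot, then a single knot can have infinitely many. The first examples are due to Eisner \cite{Eisner}, who spun a surface around an essential torus.

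It is much harder to keep Seifert surfaces apart once their interiors are allowed to move in $B^4$. Livingston \cite{Livingston} asked in 1982 whether this can be done at all for surfaces of the same genus. The surfaces of \cite{HJS} and \cite{Eisner} do become isotopic in $B^4$ (see \cite[Section 2]{HKMPS}), as do any two of the same genus for an alternating knot \cite{KMY}. The question was answered by Hayden, Kim, Miller, Park and Sundberg \cite{HKMPS}. They found pairs which stay distinct topologically, and also \emph{exotic} pairs, which are topologically but not smoothly isotopic. Further examples appear in \cite{Feher,AFMW}.

The same authors took up the question of whether a knot or link can bound infinitely many Seifert surfaces, of one genus, which stay distinct in $B^4$. They found such a family for a link with three components, using Seiberg--Witten invariants of branched covers \cite[Theorem 1.4]{HKMPS}. To our knowledge the case of knots has remained open. We settle it here.

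\begin{thm}\label{thm:main}
For every $g\ge1$ there is a knot $K\subset S^3$ of genus $g$, with Seifert surfaces $\{F_k\}_{k\in\Z}$ of genus $g$, for which the following holds. After their interiors are pushed into $B^4$, any two of the $F_k$ are topologically isotopic rel boundary, and no two are smoothly isotopic rel boundary.
\end{thm}

Such a knot has to be a satellite, since other knots have only finitely many minimal genus Seifert surfaces even in $S^3$ \cite{SS}. Our surfaces are the images of $F_0$ under the powers of a twist along the companion torus. In particular they are ambient isotopic in $S^3$, so that, as for the links of \cite{HKMPS}, it is essential to fix the boundary. When $g=1$ the knot is a twisted double of a torus knot, and $F_0$ is a cabling annulus with one band attached. Surfaces of this kind go back to Lyon \cite{Lyon}. They appear in \cite{HKMPS}, and Banks \cite{Banks} used twisting along the companion torus of such a double to find a locally infinite Kakimizu complex. What is new is the means of distinguishing the twisted surfaces in four dimensions.

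Write $\KhR^i$ for the $\gl_4$ Khovanov--Rozansky homology \cite{KR} in homological degree $i$. A surface in $B^4$ determines a class in $\KhR^0$ of its boundary. We use the following companion to this class.

\begin{thm}\label{thm:theta}
A smooth, compact, oriented, properly embedded surface $S\subset B^4$ determines a homomorphism
$$\Theta_S\colon H_1(S;\Z)\longrightarrow \KhR^{-1}(\partial S).$$
If a smooth isotopy rel boundary carries $S$ to $S'$, and induces $h\colon S\to S'$, then $\Theta_{S'}\circ h_*=\Theta_S$.
\end{thm}

We will apply $\Theta$ to two parallel copies of $F_k$, and show that its image depends on $k$. The argument has two main components.

The first is the construction of $\Theta$, together with a way of getting at the group in which it takes values. We define $\Theta$ by carrying a dot around a loop on $S$ and recording the homotopy used each time it passes a crossing. For loops which are components of a link, such sums of homotopies are familiar from work of Hedden and Ni \cite{HN} and Batson and Seed \cite{BS}. If $\partial S$ has long twist regions, we identify $\KhR^{-1}(\partial S)$ with a Hochschild homology group. This is an analogue of theorems of Rozansky \cite{Rozansky} and Willis \cite{Willis} on Khovanov homology. These matters occupy Section \ref{sec:construct}.

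The second is a linear functional on that group. Apart from its bands, our surface is swept out by a tangle $T_k$ with a symmetry of order two. One expects the ordinary class of such a surface to see a quantum invariant of the tangle only at $q=1$, where crossing changes are invisible; compare \cite{GLW,BPW,GHW}. We find that $\Theta$ sees the first derivative at $q=1$. The quantum invariant in question is the graded Lefschetz number of the symmetry, and its derivative can be computed from a skein relation. It is a non-zero multiple of $k$. This is carried out in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}
We collect the facts about foams and Hochschild homology that we need. We use the foams of Robert and Wagner \cite{RW}, and the functorial tangle invariant built from them by Ehrig, Tubbenhauer and Wedrich \cite{ETW}; see also \cite{MWW}. Differentials raise the homological degree, and commutators are graded. We suppress overall shifts in the second grading, the $q$-degree.

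\subsection{Webs and foams}
A \emph{diagram} is an oriented four-valent graph in a disk, each of whose vertices is a crossing or a \emph{wide edge}. A wide edge has two adjacent incoming and two adjacent outgoing strands, and stands for an edge labeled $2$. All other edges are labeled $1$. A \emph{web} is a diagram without crossings, and a \emph{matching} is a web without vertices or closed components. We write $\ol D$ for the reflection of $D$, with orientations reversed.

Let $R=\C[X_1,\dots,X_4]^{S_4}$, with $\deg X_i=2$. For webs with the same boundary, $\gl_4$ foams form a finitely generated graded free $R$-module $\Hom_R(W,W')$. Bending identifies it with the state space of the closed web $\ol WW'$. State spaces take disjoint unions to tensor products, and the theory is invariant under isotopies and rotations of the disk. Each point $p$ on an edge gives an endomorphism $x_p$ of degree $2$, the \emph{dot}, and the state space of a circle is $R[x]/\prod_i(x-X_i)$. Unless $R$ is mentioned we set all $X_i=0$ and work over $\C$.

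A diagram $D$ has a bounded complex of webs $\br D$, the planar tensor product of the complexes of its vertices. The complexes of the two kinds of crossing are
\begin{equation}\label{eq:crossing}
\big(\,\text{smoothing}\xrightarrow{\ \mathrm{zip}\ }q^{-1}\,\text{wide edge}\,\big),\qquad
\big(\,q\,\text{wide edge}\xrightarrow{\ \mathrm{unzip}\ }\text{smoothing}\,\big),
\end{equation}
where the oriented smoothing lies in homological degree $0$. The zip and the unzip span the lowest degree parts of their Hom spaces, and $\mathrm{unzip}\circ\mathrm{zip}$ is the difference of the dots on the two strands. For a link diagram, the homology of $\br D$ is $\KhR$. We will use the following properties.

\begin{enumerate}
\item[(P1)] \emph{Invariance} \cite{KR,Wu,ETW}. Up to homotopy equivalence, $\br D$ is unchanged by Reidemeister moves, by passing a strand over or under a wide edge, and by moving a twist of two strands from one end of a wide edge to the other.
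\item[(P2)] \emph{Functoriality} \cite[Theorem 4.5]{ETW}. Reidemeister and Morse moves of tangle diagrams induce local chain maps of homological degree $0$. Movies of tangle cobordisms which are isotopic rel boundary induce homotopic maps. This holds over $R$.
\item[(P3)] \emph{Dot sliding.} The dots just before and just after a crossing, on the same strand, are homotopic. Up to sign, the homotopy is the zip or unzip which points backwards in \eqref{eq:crossing}.
\item[(P4)] \emph{Rigidity.} Suppose that a tangle $T$ is obtained from a matching with $j$ arcs by braiding its endpoints. Then the homology of $\End(\br T)$ is $(\C[x]/x^4)^{\otimes j}$, in homological degree $0$. Its lowest degree part is spanned by the identity, and the same is true over $R$.
\end{enumerate}
The last property holds because braids act by equivalences, by (P1). This use of it follows Bar-Natan \cite{BN}.

Let $c$ be an integral $1$-chain on a tangle, with endpoints away from the crossings. Adding the homotopies of (P3), one for each signed passage of $c$ through a crossing, gives an operator $\xi_c$ of homological degree $-1$ with
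\begin{equation}\label{eq:xi}
[d,\xi_c]=x_{\partial c}.
\end{equation}
Here we have extended $p\mapsto x_p$ linearly to $0$-chains.

\subsection{Colorings}\label{subsec:colorings}
The theory is semisimple over the field $\FF=\C(X_1,\dots,X_4)$; see \cite{RoseW,RW,ETW}. A \emph{coloring} of a web assigns a color in $\{1,2,3,4\}$ to each edge, so that the two colors entering a wide edge are distinct and are the two colors leaving it. Over $\FF$, a web $W$ is the direct sum of objects $(W,c)$ indexed by its colorings, and on $(W,c)$ a dot on an edge of color $i$ acts by $X_i$. If two colored webs agree on the boundary, then the space of maps between them is one-dimensional and is spanned by an isomorphism.

Suppose that each strand of a tangle diagram is given a color. The corresponding summand of its complex is a single colored web: crossings between equal colors are smoothed, and the others become wide edges. A cobordism without closed components, each of whose components is given a color, induces an isomorphism between the summands at its two ends.

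\subsection{Hochschild homology}\label{subsec:HH}
Let $\cC$ be a $\C$-linear category and $\cB$ a dg bimodule over it. The Hochschild complex $\CH(\cC,\cB)$ is spanned by cyclically composable tensors $m\otimes f_1\otimes\dots\otimes f_j$, where $m\in\cB$ and the $f_i$ are morphisms. Each $f_i$ lowers the homological degree by one, and the Hochschild boundary of $m\otimes f$ is $mf-fm$.

Let $\cA$ be the dg category of bounded complexes over the additive closure of $\cC$. Bimodules extend to $\cA$ by taking total complexes, and the inclusion of $\CH(\cC,\cB)$ in $\CH(\cA,\cB)$ is a quasi-isomorphism. This is Morita invariance \cite{Keller}.

A first order deformation of a module gives a functional in degree $-1$, as follows. Let $\widetilde E$ be a functor from $\cC$ to finitely generated free $\C[w]/w^2$-modules, and let $E=\widetilde E/w$. Choose bases, and write $\widetilde E(f)=E(f)+w\dot f$. Then $f\mapsto\dot f$ is a derivation. For an object of $\cA$ we similarly have the first order part $\dot d$ of its differential, and the two together form the Hochschild $1$-cocycle on $\cA$ which classifies the deformation. Suppose that $\cN$ is a bimodule with a bimodule map $m\mapsto\ol m$ to $\Hom_\C(E,E)$. Capping with the cocycle and taking the supertrace gives
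\begin{equation}\label{eq:Lambda}
\begin{gathered}
\Lambda\colon H^{-1}\CH(\cA,\cN)\longrightarrow\C,\\
\Lambda(m)=\pm\str(\ol m\,\dot d),\qquad \Lambda(m\otimes f)=\pm\str(\ol m\,\dot f).
\end{gathered}
\end{equation}
Longer tensors contribute zero. The signs will play no role.

\section{Constructing the invariant and adapting it to twisted diagrams}\label{sec:construct}
In this section we prove Theorem \ref{thm:theta}. We then establish two facts which make $\Theta$ computable for our examples. The first replaces long twists by a Hochschild complex, and the second removes the twists from its coefficients.

\subsection{Carrying a dot around a surface}
Delete a point of $S^3$ which is not on $\partial S$, and regard $S$ as a cobordism in $\R^3\times[0,1]$ from the empty link to $\partial S$. Present it by a movie $\emptyset=D_0,D_1,\dots,D_N$. The $i$th move takes place in a disk $\Delta_i$ and induces $f_i\colon\br{D_{i-1}}\to\br{D_i}$.

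Every class $y\in H_1(S)$ is represented by a cycle made of a $1$-chain $c_i$ in each frame $D_i$, together with vertical segments joining $D_{i-1}$ to $D_i$ over a $0$-chain $z_i$ outside $\Delta_i$. Thus $\partial c_i=z_{i+1}-z_i$, where $z_0=z_{N+1}=0$.

\begin{defn}
The class $\Theta_S(y)$ is represented by
$$\sum_i f_N\cdots f_{i+1}\,\xi_{c_i}\,f_i\cdots f_1(1)\ \in\ \br{D_N}.$$
\end{defn}

This element has homological degree $-1$. Since $f_i$ commutes with $x_{z_i}$, its differential telescopes to zero by \eqref{eq:xi}.

\begin{proof}[Proof of Theorem \ref{thm:theta}]
The formula is additive in the cycle. To see that it depends only on $y$, note that $S$ is built from the frames and the vertical segments by attaching disks of two kinds. The first are product rectangles outside $\Delta_i$. The boundary of such a rectangle contributes zero, because $f_i$ commutes with homotopies supported outside $\Delta_i$. The second are the components of the $i$th elementary cobordism over $\Delta_i$. If one of these meets the two frames in chains $a$ and $b$, then its boundary contributes through the local map $\xi_bf_i-f_i\xi_a$. For a Morse move there are no crossings, and this map is zero. For a Reidemeister move it is a chain map of degree $-1$, which is null-homotopic by (P4).

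Movies of isotopic surfaces are related by the movie moves of Carter and Saito \cite{CS}, including the exchange of distant moves. Each of these changes a segment of the movie over one or two disks in the plane, and the part of the surface lying over them is a union of disks. We may therefore choose a cycle which meets the interior of the segment only in vertical lines, over a $0$-chain $z$ away from the disks. If $f$ is the map induced by the segment, our formula takes the form
$$vfu_1+v_1fu,$$
where $u$ is a cycle, $v$ is a chain map, $du_1=x_zu$, and $[d,v_1]=-vx_z$. By (P2) the movie move changes $f$ by $[d,H]$, where $H$ is local and so commutes with $x_z$. The formula then changes by
$$v[d,H]u_1+v_1[d,H]u=d(vHu_1-v_1Hu)+v(Hx_z-x_zH)u,$$
which is a boundary.
\end{proof}

\subsection{Cutting a diagram at long twists}\label{subsec:twists}
Consider a full twist on $2j$ strands, of which $j$ are oriented each way. Call it \emph{good} if the crossings between oppositely oriented strands have their wide edge in homological degree $-1$. This singles out one handedness. We write $\FT$ for the good full twist. A web in a rectangle has \emph{rank} at most $j$ if it is isotopic to a composite $AB$ of two webs which meet in $2j$ points.

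\begin{lem}\label{lem:twist}
On at most eight strands, $\br{\FT^n}$ is homotopy equivalent to a bounded complex of webs in which every term has homological degree at most $96$, and every term of positive rank has degree at most $104-2n$.
\end{lem}
\begin{proof}
Let $AB$ be a web which factors through $2j$ points, with $j\le4$. By (P1) we have $\br{\FT\cdot AB}\simeq\br{A\cdot\FT\cdot B}$, where the second twist is on $2j$ strands. If $j=0$ this is $AB$ again.

Suppose that $j>0$. The twist has $2j^2$ crossings between oppositely oriented strands, and $2j(j-1)$ others. All of its resolutions have degree at most $2j(j-1)\le24$. If a crossing of the first kind is smoothed, then the resolution has rank less than $j$. If none is smoothed, then the degree is at most $2j(j-1)-2j^2\le-2$.

Now start with the identity web and apply $\FT$ a total of $n$ times. At each stage replace every term by the equivalent complex just described. Along any sequence of terms $j$ drops at most four times, and the degree rises by at most $24$ on each occasion. Every other step lowers the degree by at least $2$ if $j>0$, and preserves it if $j=0$.
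\end{proof}

Let $\cW$ be the category of webs with eight endpoints, alternately oriented. Let $\cU$ be the category whose objects are the two matchings of four alternately oriented points.

\begin{lem}\label{lem:hull}
The complex of any diagram with four alternately oriented endpoints lies in the triangulated subcategory generated by the shifts of the objects of $\cU$.
\end{lem}
\begin{proof}
Induct on the number of vertices. By induction, every diagram obtained by smoothing a vertex lies in the subcategory. By \eqref{eq:crossing}, membership is then unaffected if we exchange a wide edge and a crossing of either sign. So we may assume that we have a descending tangle diagram. It is isotopic to a matching together with an unlink.
\end{proof}

Suppose that a link diagram $\KK$ has disjoint rectangles $Z_0,\dots,Z_b$, which we call \emph{gates}. We require that $Z_0$ is crossed by eight parallel strands and the others by four, with alternating orientations, and that the strands leaving $Z_i$ run directly into $n_i$ good full twists. Put $\cC=\cW\otimes\cU^{\otimes b}$. For objects $C=(W,U_1,\dots,U_b)$ and $C'=(W',U'_1,\dots,U_b')$, let
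$$\cB(C,C')$$
be the complex of the closed diagram obtained by filling $Z_0$ with $W\ol{W'}$ and $Z_i$ with $U_i\ol{U_i'}$. This is a dg bimodule over $\cC$. Bending the identity foam of $W$ gives a foam from $W\ol W$ to the parallel strands, and likewise in the other gates. These foams define a chain map
$$\ev\colon\CH(\cC,\cB)\longrightarrow\br\KK,$$
which is zero on tensors containing a morphism.

\begin{prop}\label{prop:stable}
The map $\ev$ induces an isomorphism on $H^{-1}$ if all the $n_i$ exceed a constant, which depends only on the part of $\KK$ outside the twists.
\end{prop}
\begin{proof}
The map is defined, and is natural, when the twists are replaced by arbitrary complexes of webs. Replace them by the complexes of Lemma \ref{lem:twist}. The cone of $\ev$ acquires a finite filtration, with one subquotient for each choice of a term in each complex. The Hochschild construction only lowers degrees. So if some chosen term has positive rank, the subquotient lies in degrees at most $\kappa-2\min n_i$, where $\kappa$ is independent of the $n_i$.

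It remains to see that the other subquotients are acyclic. If every chosen term has rank zero, then the half of each term which faces its gate forms a closed web with the adjacent half of the filling. Hence
$$\cB(C,C')=\Hom(B,C)\otimes P(C'),$$
where $B$ is a tuple of webs and $P$ is a contravariant functor. The map $\ev$ is the augmentation from the bar complex for $P\otimes^{\mathbf L}_{\cC}\Hom(B,-)$ to $P(B)$. If $B$ is an object of $\cC$, this is a quasi-isomorphism, since $\Hom(B,-)$ is then projective. Both sides respect cones and homotopy equivalences in $B$, so the general case follows from Lemma \ref{lem:hull}.
\end{proof}

\subsection{Rotating a web}
Place the eight endpoints at equal spacing on the boundary of the disk. Let $\delta$ be the braid, of either handedness, in which an outermost strand passes over the other seven. Pulling this strand across a diagram $D$ turns $\delta D$ into $r_1D$, where $r_1$ is a rotation of the disk through $\pi/4$. We need to know that this is compatible with foams, and not only with cobordisms of tangles.

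\begin{lem}\label{lem:rotate}
There are homogeneous homotopy equivalences $\eta_W\colon\br{\delta W}\to r_1W$ with $\eta_{W'}\circ\delta f\simeq r_1f\circ\eta_W$ for every foam $f\colon W\to W'$.
\end{lem}
\begin{proof}
We work over $R$. After a planar isotopy of $D$, the moving strand passes each vertex from its incoming side to its outgoing side. Call such a motion a \emph{sweep}. It consists of passages over vertices and of first and second Reidemeister moves. It induces a sweep of every diagram obtained by changing or smoothing the vertices of $D$.

For the passage over a wide edge, take a local homotopy equivalence given by (P1). On either side of the passage, the local complexes are obtained from a smoothing or a wide edge, together with a spare strand, by braiding. So the zip and the unzip still span the lowest degree parts of the relevant spaces of homotopy classes. We can therefore scale the equivalence to commute with the zip up to homotopy. It then commutes with the unzip as well, since $\mathrm{unzip}\circ\mathrm{zip}$ is not null-homotopic. Using the maps of (P2) for the Reidemeister moves, we obtain $\eta_W$ for every web with a sweep.

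For the passage over a crossing, take the induced map of the cones \eqref{eq:crossing}. By (P4) it is homotopic to a non-zero multiple of the map of the third Reidemeister move. Thus, for a tangle diagram $D$, we get a map $\eta_D$ which is triangular with respect to the cube of resolutions and has the $\eta_W$ on its diagonal. It is homotopic to $a(D)$ times the cobordism map of the sweep, for some $a(D)\in\C^*$. If $D$ has no crossings, then $a(D)=1$.

Define $\alpha(f)$ by $r_1\alpha(f)=\eta_{W'}\circ\delta f\circ\eta_W^{-1}$. This is an $R$-linear functor on the category of webs with sweeps. It fixes objects and zips, and by (P3) it fixes dots. We must show that it is the identity. The Hom spaces are free, so we may do this over $\FF$. There $\alpha$ acts by a scalar on the line of maps between any two colored webs with the same colored boundary. Call the two \emph{related} if the scalar is $1$. This is an equivalence relation.

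If the two colors at a wide edge do not cross each other, the zip relates the colored web to the one in which this edge is smoothed. So consider two colored webs in which the colors cross at every wide edge. Replace each wide edge by a crossing with the smaller color on top. We obtain colored tangle diagrams $D$ and $D'$, whose summands are the two given colored webs. The colors lie in separate layers, so there is a colored cobordism from $D$ to $D'$ without closed components. It commutes with the sweeps up to isotopy, and it induces an isomorphism between the summands. By (P2), our scalar is $a(D')/a(D)$.

Finally, apply the same reasoning to $D$ and its oriented smoothing $D^0$, with all strands given the same color. Both summands are then the same colored web with the same sweep, so the scalar is $1$. Thus $a(D)=a(D^0)=1$ for every $D$. Any two colored webs with the same colored boundary are therefore related.
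\end{proof}

\section{Using $\Theta$ to distinguish Seifert surfaces}\label{sec:example}
We begin with the examples. Let $S^1\times D^2\subset S^3$ be the standard solid torus, where $D^2=\{|z|\le2\}$. Fix $m=2n_0+1$, and let the circle act by
$$t\cdot(u,z)=(t^2u,\,t^{\pm m}z),$$
with the sign chosen so that the orbits twist with the good handedness. The orbit of a point $(1,z)$ with $z\ne0$ is a $(2,\pm m)$ torus knot, and it meets $\{1\}\times D^2$ in $\pm z$.

Let $p_j=e^{2\pi ij/8}$, and consider the four straight chords
\begin{equation}\label{eq:chords}
p_1p_8,\qquad p_2p_7,\qquad p_3p_6,\qquad p_4p_5
\end{equation}
in $\{1\}\times D^2$. The middle two sweep out an annulus $G$. The outer two sweep out a parallel annulus, and the region between the annuli is a product $G\times[0,1]$ with $G=G\times\{0\}$. Let $\Delta$ be a thin disk neighborhood of the arc of the unit circle through $p_1,p_2,p_3,p_4$. It sweeps out a knotted solid torus $V$, which contains $\partial G\times[0,1]$. Let $\tau$ be the equivariant diffeomorphism which restricts on $\{1\}\times D^2$ to Dehn twists just outside $\Delta$ and $-\Delta$. Extended by the identity, $\tau$ is a meridional twist of $S^3$ along $\partial V$, and it fixes $V$ pointwise.

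Let $b=2g-1$. Attach $b$ disjoint bands to $G$ so as to form an orientable surface $F$ with connected boundary $K$. We place the bands in a short piece of $V$ next to $\{1\}\times\Delta$, and we choose them so that $G\times[0,1]$ extends to a product $F\times[0,1]$, with the thickened bands in that piece. Otherwise they are arbitrary. Now insert $n_i$ good full twists in the $i$th band, and set
$$F_k=\tau^k(F),\qquad S_k=\tau^k(F\times\{0,1\}).$$
Each $F_k$ is a Seifert surface for $K$ of genus $g$. We orient the two components of $S_k$ oppositely. The link $\KK=\partial S_k$ does not depend on $k$. We keep the same names for these surfaces after pushing their interiors into $B^4$.

\subsection{What classical methods give}
The diffeomorphism $\tau^k$ carries $F_0$ to $F_k$. So these surfaces have congruent Seifert forms and equivalent complementary sutured manifolds, and the method of \cite{HJS} does not separate them. In fact no invariant of topological isotopy in $B^4$ does.

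\begin{prop}\label{prop:top}
The surfaces $F_k\subset B^4$ are topologically isotopic rel boundary.
\end{prop}
\begin{proof}
The exterior of a pushed-in Seifert surface has fundamental group $\Z$. Conway and Powell \cite[Theorem 1.3]{CP} prove that two surfaces in $B^4$ with this group, with the same genus and the same boundary knot $K$, are topologically ambient isotopic rel boundary under the following condition: there is an isometry between the $\Z[t^{\pm1}]$-valued intersection forms of their exteriors which induces the identity on the Alexander module of $K$.

Extend $\tau^k$ to a diffeomorphism of $B^4$ which is a product on a collar containing the surfaces. It carries $F_0$ to $F_k$, and so gives an isometry, whose effect on the Alexander module is that of $\tau^k$. Now $K$ has winding number zero in $V$. Hence the infinite cyclic cover of its complement consists of a connected cover of $V\setminus K$ and of copies of the exterior of $V$. The first homology of each copy is carried by its boundary torus. The Alexander module is thus generated by cycles lying over $V\setminus K$, where $\tau$ is the identity.
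\end{proof}

\begin{lem}\label{lem:genus}
If $n_1,\dots,n_b$ are large compared with $n_0$, then $K$ has genus $g$.
\end{lem}
\begin{proof}
Take a basis for $H_1(F)$ consisting of the core of $G$ and, for each $i$, a loop which crosses the $i$th band once and misses the other bands. In the Seifert matrix $A$, the first diagonal entry is $\pm2m$. Adding a good twist to the $i$th band changes only the corresponding diagonal entry, by $\pm1$ with the same sign. So $A+A^T$ is definite when $n_1,\dots,n_b$ are large, and $K$ has signature $\pm2g$.
\end{proof}

\subsection{The technique}
The rest of the work goes into the following statement.

\begin{prop}\label{prop:key}
If $n_0,\dots,n_b$ are all sufficiently large, then there is a linear map $\Lambda\colon\KhR^{-1}(\KK)\to\C$ such that $\Lambda\circ\Theta_{S_0}=0$ and $\Lambda\circ\Theta_{S_k}\ne0$ for every $k>0$.
\end{prop}

Let us first describe the diagram we will use. Straighten the arc of the unit circle from $p_1$ to $p_8$ which passes through all of the $p_j$, and view it from the side containing the origin. The link $\partial G\times\{0,1\}$ becomes the closure of the braid $\delta^{4m}=\delta^4\,\FT^{n_0}$, with alternating orientations. The bands alter this diagram by a tangle on strands $1,\dots,4$, which we place at the end of the braid. Put a gate $Z_0$ at the disk $\{1\}\times D^2$, between this tangle and $\FT^{n_0}$. Put a gate $Z_i$ across the $i$th thickened band, next to its twists.

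Proposition \ref{prop:stable} now identifies $\KhR^{-1}(\KK)$ with a Hochschild homology group. We will construct a deformation of a module, define $\Lambda$ by \eqref{eq:Lambda}, and lift $\Theta_{S_k}(y)$ to a Hochschild cycle.

The cycle will involve the arcs in which $S_k$ meets the gates. In $Z_i$, for $i>0$, these are the cocores of two parallel bands. They form one of the two objects of $\cU$, which we call $U^0$. We call the other object $U^1$. In $Z_0$ they are the images of the chords \eqref{eq:chords} under $\tau^k$. Pushed off the disk, these form the tangle
\begin{equation}\label{eq:Tk}
T_k=(\beta^k\otimes\beta^k)\,T_0.
\end{equation}
Here $T_0$ is the matching \eqref{eq:chords}, and $\beta$ is a full twist on four strands, applied at the endpoints $1,\dots,4$ and at the endpoints $5,\dots,8$. Let $r=r_1^4$ be the rotation through $\pi$. Call a diagram \emph{symmetric} if it is invariant under $r$ and misses the center of the disk. The diagram \eqref{eq:Tk} is symmetric. We take its arcs to be oriented from the odd endpoints to the even ones.

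\subsection{Calculation}
\subsubsection{The module}
Color the endpoints $1,\dots,8$ by
$$c_0=(1,2,3,4,2,1,4,3).$$
The straight chords $1\to6$, $3\to8$, $5\to2$, $7\to4$ join equal colors. They meet in four points, like the symbol $\#$. Let $W_\#$ be the web with a wide edge at each of these points.

In any coloring of a web which extends $c_0$, each color contains a path between its two endpoints. Four pairs of these paths are forced to cross, and only two colors pass through a wide edge. So a web with fewer than four wide edges has no such coloring, and $W_\#$ has exactly one. An element of $\End_R(W_\#)$ acts on the corresponding summand by a scalar in $\FF$. This scalar is integral over $R$, and so lies in $\C[X_1,\dots,X_4]$. Now specialize
$$X_1=X_2=w,\qquad X_3=X_4=-w,$$
and write $\Hom_w=\Hom_R\otimes_R\C[w]$. We obtain a homomorphism of graded algebras $\phi\colon\End_w(W_\#)\to\C[w]$. Define
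$$M(W)=\Hom_w(W_\#,W)\big/\{\,u:\phi(vu)=0\text{ for all }v\in\Hom_w(W,W_\#)\,\}.$$
This is a functor on webs and foams over $R$. Call the endpoints $1,2,5,6$ \emph{positive}, and the other four \emph{negative}.

\begin{lem}\label{lem:M}
The functor $M$ has the following properties.
\begin{enumerate}
\item Each $M(W)$ is a finitely generated graded free $\C[w]$-module, and $M(W_\#)$ has rank one.
\item If no coloring of $W$ extends $c_0$, then $M(W)=0$.
\item A dot acts by $w$ at a positive endpoint, and by $-w$ at a negative one.
\item The rotation $r_1^2$ induces natural isomorphisms $M(W)\cong M(r_1^2W)$ which send $w$ to $-w$. Their squares are $\C[w]$-linear isomorphisms $M(W)\cong M(rW)$.
\item The functor $M/w^2$ descends to $\cW$, where the $X_i$ are zero.
\end{enumerate}
\end{lem}
\begin{proof}
By construction $M(W)$ is finitely generated and torsion-free, and $\phi$ identifies $M(W_\#)$ with $\C[w]$. Dots at the endpoints commute with all foams, and so does the projection onto the summands with boundary coloring $c_0$. This gives (2) and (3). The rotation $r_1^2$ preserves $W_\#$, and changes $c_0$ by a permutation of the colors which exchanges $\{1,2\}$ with $\{3,4\}$. Hence $\phi(r_1^2f)(w)=\phi(f)(-w)$, and rotating foams gives (4). Finally, the elementary symmetric functions of $(w,w,-w,-w)$ are $0,-2w^2,0,w^4$, which vanish modulo $w^2$.
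\end{proof}

\subsubsection{The functional}
For a tuple $U$ of objects of $\cU$, write $U=U^0$ if every entry is $U^0$.

Consider the diagram defining $\cB((W,U),(W',U'))$. Each thickened band has been cut in two, and we can retract the halves to their feet, undoing the twists as we go. A half capped by $U^0$ disappears. A half capped by $U^1$ leaves a cap and a cup on strands $1,2$ or on strands $3,4$. Call the resulting crossingless tangle $Y_{U,U'}$. The morphisms of $\cU$ are spanned by dotted cobordisms, so by (P2) and (P3) the retraction is compatible with them. Next apply Lemma \ref{lem:rotate} a total of $4m$ times, recalling that $m$ is odd. We conclude that $\cB$ has homology only in degree $0$, and that this homology is the bimodule
$$\cN\big((W,U),(W',U')\big)=\Hom(W',\,Y_{U,U'}\,rW).$$
Let $\cB_{\le0}\subset\cB$ be the sub-bimodule consisting of the cycles of degree $0$ and all elements of negative degree. We have quasi-isomorphisms of bimodules $\cB\leftarrow\cB_{\le0}\to\cN$. Together with Proposition \ref{prop:stable} and Morita invariance, they give
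\begin{equation}\label{eq:identify}
\KhR^{-1}(\KK)\ \cong\ H^{-1}\CH(\cA,\cB_{\le0})\ \cong\ H^{-1}\CH(\cA,\cN).
\end{equation}
The first map is induced by $\ev$, which extends to complexes as the usual evaluation pairing between a complex and its dual.

Let $\varepsilon$ be the functor on $\cU$ which sends $U^0$ to $\C$, sends $U^1$ to $0$, and kills all morphisms of positive degree. Set
$$\widetilde E=(M/w^2)\otimes\varepsilon^{\otimes b},\qquad E=(M/w)\otimes\varepsilon^{\otimes b}.$$
If $U=U'=U^0$, an element $m$ of $\cN$ is a foam $W'\to rW$. We let $\ol m$ be the reduction modulo $w$ of the map $M(W')\to M(rW)\cong M(W)$. In all other cases we put $\ol m=0$.

This is a bimodule map. It is clearly compatible with $\cW$. A dot on $U^0$ acts on $\cN$ as a dot at an endpoint, which is zero modulo $w$ by Lemma \ref{lem:M}(3). It remains to see that $\ol m=0$ whenever $m$ is obtained by acting with a saddle on an element for which $U$ or $U'$ has an entry $U^1$. Such an $m$ factors through a web $Y_{U,U'}\,rW$ with an arc joining the endpoints $1,2$ or the endpoints $3,4$. These have different colors, so $M$ vanishes on this web by Lemma \ref{lem:M}(2).

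Choose homogeneous bases of the modules $M(W)$. Then \eqref{eq:Lambda} and \eqref{eq:identify} define $\Lambda\colon\KhR^{-1}(\KK)\to\C$. Nothing in the definition depends on $k$.

\subsubsection{Lefschetz numbers}
Let $T$ be a symmetric diagram. Rotation permutes its crossings, and with the usual signs for permuting tensor factors it gives an isomorphism $\sigma\colon\br T\to r\br T$. By Lemma \ref{lem:M}(4), we get a $\C[w]$-linear involution $s$ of the complex $M(\br T)$. Let $Q$ be the operator which multiplies each basis vector of this complex by its $q$-degree, and put
$$\cL_T(q)=\str\big(s\,q^Q\bigm| M(\br T)/w\big),\qquad \chi(T)=\cL_T(1),\qquad \ell(T)=\cL_T'(1).$$
Polynomials of this type were studied for periodic links by Politarczyk \cite{Pol}. We use $\ell(T)$ only when $\chi(T)=0$, and in that case it is unaffected by an overall shift in $q$-degree.

\begin{lem}\label{lem:derivative}
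Suppose that a symmetric tangle diagram $T$ has an arc $\gamma$ joining a positive endpoint to a negative one. Then $\chi(T)=0$ and
$$\str\big(\xi_\gamma\,s\,\dot d\bigm|M(\br T)/w\big)=\pm\ell(T).$$
\end{lem}
\begin{proof}
Work in $M(\br T)$, and put $h=\xi_\gamma s$. By \eqref{eq:xi} and Lemma \ref{lem:M}(3), we have $dh+hd=\pm2ws$. The diagonal entries of $s$ are constants, since $s$ has degree zero. Taking supertraces gives $\chi(T)=0$.

The differential is homogeneous and $w$ has degree $2$, so $2w\,\partial_wd=dQ-Qd$. Since $d$ and $hQ$ are odd, $\str(hQd)=-\str(dhQ)$. Thus
$$2w\str(h\,\partial_wd)=\str\big((hd+dh)Q\big)=\pm2w\str(sQ)=\pm2w\,\ell(T).$$
Divide by $2w$ and set $w=0$.
\end{proof}

\begin{lem}\label{lem:skein}
For $k\ge0$ we have $\ell(T_k)=8ka$, where $a$ is an odd integer.
\end{lem}
\begin{proof}
A symmetric pair of Reidemeister moves, away from the center, induces a homotopy equivalence which commutes with $s$. So it preserves $\cL_T$ up to a power of $q$.

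Only symmetric resolutions contribute to $\cL_T$. Let $T^+$ and $T^-$ be diagrams which differ at a symmetric pair of crossings, and let $T^0$ and $T^1$ have smoothings and wide edges there, respectively. By \eqref{eq:crossing}, up to overall shifts,
$$\cL_{T^\pm}=\cL_{T^0}-q^{\pm2}\cL_{T^1}.$$
The minus sign comes from exchanging two factors of odd degree. It follows that $\chi(T^+)=\chi(T^-)$. Hence $\chi$ is invariant under symmetric homotopies of a tangle which avoid the center. Moreover, if $\chi(T^\pm)=0$, then $\chi(T^1)=\chi(T^0)$ and
\begin{equation}\label{eq:skein}
\ell(T^+)-\ell(T^-)=-4\chi(T^0).
\end{equation}

By Lemma \ref{lem:M}(2) we have $\cL_{T_0}=0$, so $\chi$ vanishes on everything symmetrically homotopic to $T_0$. We pass from $T_{k+1}$ to $T_k$ by six symmetric pairs of crossing changes, one for each pair $\{i,j\}$ of the four strands of $\beta$. Let us find $\chi(T^0)$ in each case.

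For $\{1,4\}$ and $\{2,3\}$ the strands are oppositely oriented, and $T^0$ has an arc joining the endpoints $i$ and $j$. One of these is positive and the other is negative, so $\chi(T^0)=0$ by Lemma \ref{lem:derivative}.

In the other four cases $T^0$ has no closed components. Its homotopy class is determined by the angles through which the arcs starting at $1$ and at $3$ turn about the center. In units of $\pi/4$, these angles are $(-1,3)$ for $T_0$. Following the arcs through the smoothed crossings gives:
$$\begin{array}{c|cccc}
\{i,j\}&\{1,2\}&\{3,4\}&\{1,3\}&\{2,4\}\\ \hline
\text{angles}&(1,1)&(1,1)&(5,-3)&(-3,5)
\end{array}$$
For instance, in the case $\{1,3\}$ the arc from $1$ moves over to position $3$ and then follows the chord to $6$, while the arc from $3$ moves over to position $1$ and follows the chord to $8$.

The class $(1,1)$ contains a matching with an arc from $1$ to $2$, so it has $\chi=0$ by Lemma \ref{lem:M}(2). The classes $(5,-3)$ and $(-3,5)$ are exchanged by $r_1^2$, so by Lemma \ref{lem:M}(4) they have the same value $\chi_*$. The crossings $\{1,3\}$ and $\{2,4\}$ are both between coherently oriented strands of $\beta$, and so have the same sign. By \eqref{eq:skein},
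$$\ell(T_{k+1})-\ell(T_k)=\pm8\chi_*,$$
with a sign independent of $k$.

It remains to show that $\chi_*$ is odd. The trace of an involution has the parity of the dimension. So $\chi_*$ is congruent modulo $2$ to the Euler characteristic of $M(\br{T^0})/w$. By (P1) and \eqref{eq:crossing}, this Euler characteristic is invariant under all Reidemeister moves and crossing changes, symmetric or not. It therefore depends only on how $T^0$ pairs up the endpoints, and this pairing is $1\to6$, $3\to8$, $5\to2$, $7\to4$. So we may compute with four straight chords, which have four crossings. Every resolution other than $W_\#$ has fewer than four wide edges, and $M$ vanishes on it. Since $M(W_\#)$ has rank one, the Euler characteristic is $\pm1$.
\end{proof}

\subsubsection{Distinguishing the surfaces}
\begin{proof}[Proof of Proposition \ref{prop:key}]
Cut $S_k\subset S^3$ along the arcs in which it meets the gates. What remains is four disjoint disks. This gives a movie of $S_k\subset B^4$ in two parts. The lower part consists of the disks, and ends at a diagram $D$ of the unlink which they bound. The upper part takes place in the gates, and reattaches the arcs by saddles. If $C$ denotes the object $(\br{T_k},U^0,\dots,U^0)$ of $\cA$, then $\br D=\cB(C,C)$.

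We first identify the maps of the two parts, up to non-zero scalars. The disks give a class which spans the lowest degree part of the homology of the unlink. By (P4), so does the isomorphism
$$\sigma\in\Hom(\br{T_k},r\br{T_k})=\cN(C,C).$$
So the lower part is represented by a cycle $\psi\in\cB_{\le0}(C,C)$ lifting $\sigma$. Such a lift exists because $\cB_{\le0}\to\cN$ is a surjective quasi-isomorphism. In $Z_0$, the upper part is the conjugate by a braid of the four saddles from $T_0\ol{T_0}$ to the parallel strands. Hence it spans the lowest degree part of the space of homotopy classes of maps from $\br{T_k\ol{T_k}}$ to the parallel strands. Bending identifies this space with the homology of $\End(\br{T_k})$, and takes $\ev$ to the identity. So the upper part is locally homotopic to a non-zero multiple of $\ev$. In the other gates the two agree.

Now let $y\in H_1(S_k)$. The lower part is a union of disks, and so is the upper part over the gates. We may therefore represent $y$ by a chain $c$ in $D$, by vertical segments at the edges of the gates, and by straight strands crossing the gates in $\KK$. Thus
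$$\partial c=\sum_p\nu_p\,(p^+-p^-),$$
where $p$ runs over the strands through the gates, $p^\pm$ are the two ends of $p$, and $\nu_p\in\Z$. Each component of $D$ bounds one of the disks and contains just one arc of $\ol{T_k}$. Adding components to $c$, we can arrange that it avoids $\ol{T_k}$. Write $c_T$ for the part of $c$ in $T_k$, which is a linear combination of arcs.

The straight strands have no crossings. So $\Theta_{S_k}(y)$ is a non-zero multiple of the class of $\ev(\xi_c\psi)$. Here the replacement of the two parts by $\psi$ and $\ev$ is justified by the last computation in the proof of Theorem \ref{thm:theta}. We have $d(\xi_c\psi)=x_{\partial c}\psi$, and $x_{p^\pm}$ are the left and right actions of the dot $x_p\in\End(C)$. Hence, with the appropriate sign,
$$\zeta=\xi_c\psi\pm\sum_p\nu_p\,\psi\otimes x_p$$
is a cycle in $\CH(\cA,\cB_{\le0})$, and $\ev(\zeta)=\ev(\xi_c\psi)$.

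The part of $\xi_c$ coming from crossings outside the gates lowers the internal degree of $\cB_{\le0}$. It is therefore killed by the projection to $\cN$, and the image of $\zeta$ in $\CH(\cA,\cN)$ is $\xi_{c_T}\cdot\sigma\pm\sum\nu_p\,\sigma\otimes x_p$. By \eqref{eq:Lambda},
$$\Lambda(\zeta)=\pm\str(\xi_{c_T}\,s\,\dot d)\pm\sum_p\nu_p\str(s\,\dot x_p),$$
with supertraces taken on $M(\br{T_k})/w$. If $k=0$ this complex is zero, and so $\Lambda\circ\Theta_{S_0}=0$.

Suppose that $k>0$. We have $\dot x_p=\pm1$ in the gate $Z_0$, and $\dot x_p=0$ in the others. So the sum over $p$ is a multiple of $\chi(T_k)=0$. Choose $y$ to run along one arc $\gamma$ of $T_k$ and to return along $\KK$. This is possible because each component of $S_k$ has connected boundary. Then $c_T=\gamma$. Every arc of $T_k$ joins a positive endpoint to a negative one, so Lemmas \ref{lem:derivative} and \ref{lem:skein} give
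$$\Lambda(\zeta)=\pm\ell(T_k)=\pm8ka\ne0.\qedhere$$
\end{proof}

\subsection{Consequences}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0$ large enough for Proposition \ref{prop:key}. Then choose $n_1,\dots,n_b$ large enough for both that proposition and Lemma \ref{lem:genus}. The $F_k$ have minimal genus, and they are topologically isotopic rel boundary by Proposition \ref{prop:top}.

Suppose that $F_i$ and $F_j$ are smoothly isotopic rel boundary, with $i<j$. Applying the extension of $\tau^{-i}$ to $B^4$, we find that $F_0$ is isotopic rel boundary to $F_k$, where $k=j-i>0$. Extend this to an ambient isotopy which fixes $S^3$. It carries $S_0$ to the union of $F_k$ with a push-off along some normal vector field, and along $K$ this field agrees with the one defining $S_k$.

The two fields differ, up to homotopy rel boundary, by a class in $H^1(F_k,K;\Z)$. Since $K$ is connected, this group injects into $H^1(F_k;\Z)$. Both fields push every loop on $F_k$ to a loop which is null-homologous in $B^4\setminus F_k$, so the class is zero. It follows that $S_0$ and $S_k$ are smoothly isotopic rel boundary. By Theorem \ref{thm:theta}, the maps $\Theta_{S_0}$ and $\Theta_{S_k}$ have the same image. This contradicts Proposition \ref{prop:key}.
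\end{proof}

The theorem can also be read as a statement about a single surface.

\begin{cor}
Every power of $\tau\colon(S^3,K)\to(S^3,K)$ extends to a homeomorphism of the pair $(B^4,F_0)$. No non-zero power extends to a diffeomorphism of this pair.
\end{cor}
\begin{proof}
We know that $\tau^k$ extends to a diffeomorphism $(B^4,F_0)\to(B^4,F_k)$, so the first claim follows from Proposition \ref{prop:top}. If the second claim failed, a diffeomorphism of $B^4$ fixing $S^3$ would carry $F_0$ to $F_k$, for some $k\ne0$. After an isotopy rel $S^3$ this diffeomorphism is the identity on a collar, and $F_0$ can be isotoped into that collar. So $F_0$ and $F_k$ would be smoothly isotopic rel boundary.
\end{proof}

\section{Directions for further work}
We used long twists only to control $\KhR^{-1}(\KK)$, and we have made no attempt to keep them short. The same construction makes sense for the doubled trefoil of \cite{HKMPS}. It would be interesting to know whether that knot already bounds infinitely many genus one Seifert surfaces which are distinct in $B^4$.

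A second problem is to decide which torus twists survive in the four-ball. If a surface meets the exterior of the companion in parallel copies of one Seifert surface, then the twist can be undone \cite[Section 2]{HKMPS}. We have seen that it need not be undone when the surface meets that exterior in a cabling annulus. The case of two disjoint, non-isotopic Seifert surfaces of the companion is not covered by either argument.

Finally, one could ask for a Floer theoretic proof of Theorem \ref{thm:main}. Knot Floer homology does distinguish infinite exotic families of surfaces in $B^4$, obtained by rim surgery \cite{JMZ}. Our calculation, however, depends on dividing four colors into two pairs, and we do not know what should take the place of this in Floer homology.

\end{document}
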